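# A quantized current and a singular continuous critical line in a long-range Anderson model with broken time-reversal symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the disordered chain with hopping $e^{i\theta\,\mathrm{sign}(n-m)}|n-m|^{-a}$, $0<a<1$, for which a delocalization transition at $|\theta|=\pi a/2$ was recently predicted. We prove three statements, each valid at every strength of Gaussian disorder. Above this line the spectrum is simple and purely absolutely continuous, and every wave packet is transmitted in one direction. Below it there is no absolutely continuous spectrum. The line itself is a separate critical phase, with purely singular continuous spectrum. The proof uses an energy-resolved current that bounds the number of extended channels. This current equals one above the line and is a proper fraction on it.

*Introduction.* Short-range disordered chains are Anderson localized [1], whereas resonance counting suggests delocalization once the hopping decays more slowly than $1/r$ [2]. Translation-invariant hopping [3] evades this expectation. Its eigenstates were found to stay algebraically localized for $a<1$ [4], which was explained by the matrix inversion trick [5].

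Pain, Roy, Bardarson and Khaymovich [6] added a phase $\theta$ that breaks time-reversal symmetry. They predicted localization for $|\theta|<\pi a/2$ and delocalization for $|\theta|\ge\pi a/2$. Their evidence for delocalization is the failure of the inversion trick, the fixed sign of the group velocity, and numerics.

The rigorous results closest to this model concern summable hopping. Localization is known at strong disorder for $a>1$ [7,8]. For real hopping it is known at any disorder for $a>8$ [9] and, with uniformly distributed potentials, for $a>3/2$ [10]; see also [11]. For unitary models, a nonzero index with trace-class flux forces absolutely continuous (ac) spectrum [12]. That theorem does not exclude coexisting singular spectrum, and the flux in our model is not even compact at $|\theta|=\pi a/2$. The endpoint $a=1$, $|\theta|=\pi/2$ is the Calogero–Moser ensemble of Ref. [13], whose rank-one commutator is a prototype for the one used below.

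Here we prove that the threshold is exact, identify the delocalized phase as a single chiral channel, and show that the critical line does not belong to that phase.

*Model.* On $\ell^2(\mathbb Z)$ we consider

$$H=T+V,\qquad V=\sum_n\epsilon_n|n\rangle\langle n|,\qquad \langle n|T|m\rangle=\frac{e^{i\theta\,\mathrm{sign}(n-m)}}{|n-m|^{a}}\quad(n\ne m),$$

with $0<a<1$ and $\langle n|T|n\rangle=0$. The $\epsilon_n$ are independent centered Gaussians of variance $W^2>0$. Reflection reverses $\theta$, so we take $-\pi/2\le\theta\le0$. The operator $T$ is defined as a Fourier multiplier, and $H$ is almost surely self-adjoint (Sec. S1). We write $\mathbb E$ for the disorder average.

*Phase Diagram.* Our main result is the following.

**Theorem.** *For every $0<a<1$ and $W>0$, almost surely:*

1. *If $|\theta|>\pi a/2$, then $H$ is unitarily equivalent to multiplication by $E$ on $L^2(\mathbb R,dE)$.*
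2. *If $|\theta|=\pi a/2$, the spectrum is $\mathbb R$ and is purely singular continuous.*
3. *If $|\theta|<\pi a/2$, there is no ac spectrum.*

*Part 1, and the absence of eigenvalues in part 2, hold for every stationary ergodic potential of finite variance.*

Parts 1 and 2 are the principal contribution. Part 3 adapts the barrier argument of Simon and Spencer [14].

*Spectrum.* Hurwitz's formula gives the dispersion of $T$ for $0<p<2\pi$:

$$\mathcal E(p)=(2\pi)^{a-1}\Big[c_-\,\zeta\big(1-a,\tfrac p{2\pi}\big)+c_+\,\zeta\big(1-a,1-\tfrac p{2\pi}\big)\Big],$$

where $c_\pm=2\Gamma(1-a)\sin(\frac{\pi a}2\pm|\theta|)$. Up to smooth terms, $\mathcal E=c_-p^{a-1}$ near $0$ and $\mathcal E=c_+(2\pi-p)^{a-1}$ near $2\pi$. The group velocity is

$$v(p)=\mathcal E'(p)=(1-a)\sum_{k\ge0}\big[c_+(2\pi k+2\pi-p)^{a-2}-c_-(2\pi k+p)^{a-2}\big].$$

For $|\theta|\ge\pi a/2$ we have $c_-\le0<c_+$, so $v\ge v_0>0$ on the whole zone.

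Regard $\mathcal E$ as a path on the circle $\mathbb R\cup\{\infty\}$. Below the line it is a closed path that does not wind. Above the line it winds once. On the line it is an open arc from $E_*=2\zeta(a)\cos\theta$ to $+\infty$.

*Matrix inversion and the current.* With an imaginary offset, the inverse $M=(T-i)^{-1}$ exists in all three cases. Its symbol is continuous off the critical line and jumps on it.

Let $|\theta|\ge\pi a/2$. The averaged spectral projection $\mathbb E\,1_\Delta(H)$ is a Fourier multiplier $A_\Delta(p)\ge0$. We define the current carried by the energy set $\Delta$ as

$$\nu(\Delta)=\int_0^{2\pi}v(p)A_\Delta(p)\,dp .$$

Let $\mathsf n(E)$ be the multiplicity of the ac spectrum at $E$. The Supplementary Material proves three facts.

**Proposition 1 (sum rule).** *The measure $\nu$ has a density with $0\le\nu(E)\le1$. On the critical line, $\int_{-\infty}^{E_*-1}\nu\,dE\le\mathbb E\epsilon_0^2$.*

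**Proposition 2 (channel bound).** *Almost surely, $\mathsf n(E)\le\nu(E)$ for almost every $E$.*

**Proposition 3.** *For Gaussian disorder, $\nu(E)$ is real analytic on $\mathbb R$.*

On the critical line, Propositions 1 and 3 give $0<\nu(E)<1$ outside a discrete set. A channel needs a full unit of current, so Proposition 2 forces $\mathsf n=0$. Since $\nu$ charges every interval, the spectrum is $\mathbb R$ by ergodicity. Eigenvalues are excluded in Sec. S5, which completes part 2. Parts 1 and 3 are proved in Secs. S4 and S7.

*Wave-Packet Dynamics.* Write $\phi_t=e^{-itH}\phi$. Above the line, almost surely every normalized state satisfies

$$\lim_{t\to+\infty}\sum_{n\ge0}|\phi_t(n)|^2=1,\qquad\lim_{t\to-\infty}\sum_{n\ge0}|\phi_t(n)|^2=0. \tag{1}$$

If the spectral amplitude $\phi(E)$ is bounded and compactly supported, the time spent on $L$ sites obeys

$$\lim_{L\to\infty}\frac1L\int dt\sum_{n=1}^L|\phi_t(n)|^2=\int2\pi\rho(E)\,|\phi(E)|^2dE, \tag{2}$$

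where $\rho$ is the density of states. In this sense transport is ballistic, with speed $1/2\pi\rho(E)$.

On the critical line, part 2 implies that the time average of $|\langle\phi|\phi_t\rangle|^2$ tends to zero, while its time integral diverges for every $\phi\neq0$.

*Conclusion and Outlook.* The chain has ac spectrum exactly when $|\theta|>\pi a/2$, at any disorder strength. The phase boundary carries a fractional current and is singular continuous. We have not proved that the singular spectrum below the line is pure point, nor the decay exponent $2-a$ predicted there [6]. The fractal dimensions on the line also remain to be computed.

---

# Supplementary Material

In Secs. S1–S5 the potential is any stationary ergodic sequence with $\mathbb E\epsilon_0^2<\infty$. We use the following notation:

- $I$ is a compact energy interval, $P=1_I(H)$ and $G=(H-i)^{-1}$.
- $X$ is the position operator, $F_L=F(X/L)$, and $\Theta_x$ projects onto the sites $n\ge x$.
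- $\|\cdot\|_1$ is the trace norm. Fourier multipliers are identified with their symbols.

## S1. The commutator formula

**Definition of $H$.** The bounded translation-covariant random operators form a finite von Neumann algebra with trace $\operatorname{tr}B=\mathbb E\langle0|B|0\rangle$. Both $T$ and $V$ are affiliated with it. The sum of two self-adjoint affiliated operators is essentially self-adjoint on the intersection of their domains [15]. Hence $D(T)\cap D(V)$ is almost surely a core for a self-adjoint $H$.

**A weighted trace norm.** For nonrandom $g\in D(T)$ we have $(T\pm i)g=(H\pm i)g-Vg$, so

$$\mathbb E\|G(T\pm i)g\|^2\le C\|g\|^2. \tag{S1}$$

By continuity, $G(T\pm i)g$ and $P(T\pm i)g$ are defined for all nonrandom $g\in\ell^2$. For a nonrandom trace-class operator $K=\sum_j|g_j\rangle\langle h_j|$, put $\hat K=(T-i)K(T-i)$. Then

$$|||\hat K|||:=\mathbb E\|G\hat KG\|_1\le C\|K\|_1 .$$

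Such objects are always understood as sandwiched between resolvents or $P$.

If $F$ is bounded and diagonal, and $[F,M]$ is trace class, then

$$[H,F]=(T-i)[F,M](T-i). \tag{S2}$$

Indeed, the two forms agree on the core because $V$ commutes with $F$. Choosing $g_j,h_j\in D(T)$, the sandwiched series converges almost surely in trace norm, so the identity extends by density.

**Regularity of $M$.** Write the symbol $m=1/(\mathcal E-i)$ as

$$m(p)=m_0(p)+c\,(p-\pi),$$

with $m_0$ continuous on the circle. Here $c=0$ off the critical line, and $c=-1/[2\pi(E_*-i)]$ on it.

With $x=\operatorname{dist}(p,2\pi\mathbb Z)$, we have $|m_0'|\le Cx^{-a}$ and $|m_0''|\le Cx^{-1-a}$. The second difference of $m_0$ with step $h$ therefore has $L^1$ norm $O(h^{2-a})$. Thus $m_0$ lies in the Besov space $B=B^1_{1,1}$.

Peller's theorem [16] states that $\|[\Theta_x,g]\|_1\le C\|g\|_B$. Summing over steps gives

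$$\|[F_L,g]\|_1\le C\operatorname{Var}(F)\|g\|_B. \tag{S3}$$

Now let $|\theta|\ge\pi a/2$. Since $\int v/(1+\mathcal E^2)\,dp\le\pi$, the symbol $r=v^{1/2}m$ is in $L^2$. By (S1) we may define

$$\chi_n=v^{1/2}|n\rangle,\qquad J_L(f)=\frac1L\sum_nf(n/L)|\chi_n\rangle\langle\chi_n| .$$

Note that $\nu(\Delta)=2\pi\,\mathbb E\|1_\Delta(H)\chi_0\|^2$. Let $K_L$ be the matrix $[F(n/L)-F(n'/L)]/(n-n')$, with diagonal entries $F'(n/L)/L$.

**Lemma 1.** *Let $F$ be smooth with $F',F''=O(x^{-2})$. If $c\ne0$, assume that $K_L$ is trace class. Then, in the norm $|||\cdot|||$,*

$$i[H,F_L]=J_L(F')+c\hat K_L+o(1)\qquad(L\to\infty). \tag{S4}$$

*Proof.* Put $f_L=F'(X/L)/L$. By (S2) it suffices to show that

$$\|i[F_L,m]-cK_L-rf_Lr\|_1\to0 .$$

For a smooth periodic symbol $g$, expanding in shifts gives $\|[f_L,g]\|_1\to0$ and $\|i[F_L,g]+f_Lg'\|_1\to0$. For any symbols $g_1,g_2\in L^2$,

$$\|g_1f_Lg_2\|_1\le C\|g_1\|_{L^2}\|g_2\|_{L^2}.$$

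The sawtooth $p-\pi$ has off-diagonal kernel $1/[i(n-n')]$. Hence $i[F_L,p-\pi]=K_L-f_L$ exactly.

Choose smooth $m_1,r_1$ with $\|m_0-m_1\|_B\le\delta$ and $\|r-r_1\|_{L^2}\le\delta$. By (S3) and the bounds above, the operator in question equals $f_Lg$ up to $O(\delta)+o(1)$, where $g=-m_1'-c-r_1^2$.

Since $r^2=-m_0'-c$ and $B\subset W^{1,1}$, we have $\|g\|_{L^1}=O(\delta)$. Factor $g=g_1g_2$ with $g_1=(|g|^2+\delta^2)^{1/4}$. Both factors are smooth, with squared $L^2$ norm $O(\delta)$. Commuting $g_1$ through $f_L$ gives $\|f_Lg\|_1=O(\delta)+o(1)$. ∎

For $F=y_\zeta(x)=(x-\zeta)^{-1}$ with $\operatorname{Im}\zeta>0$, the matrix $K_L$ has rank one. With $k_\zeta(n)=L^{-1/2}y_\zeta(n/L)$,

$$c\hat K_L=|\alpha_\zeta\rangle\langle\beta_\zeta|,\qquad\alpha_\zeta=-c(T-i)k_\zeta,\qquad\beta_\zeta=(T+i)\bar k_\zeta. \tag{S5}$$

By (S1), $\mathbb E\|P\alpha_\zeta\|^2$ and $\mathbb E\|P\beta_\zeta\|^2$ are bounded uniformly in $L$, locally uniformly in $\zeta$.

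## S2. The sum rule

Truncate both $\mathcal E$ and the $\epsilon_n$ to $[-\Lambda,\Lambda]$. Call the resulting dispersion $\mathcal E_\Lambda$ and the Hamiltonian $H'$. Let $D_q$ be the multiplier equal to $\mathcal E_\Lambda(p+q)-\mathcal E_\Lambda(p)$ for $p<2\pi-q$, and zero otherwise.

The gauge transform $e^{-iqX}H'e^{iqX}$ has the same integrated density of states as $H'$. It differs from $H'+D_q$ only on a momentum window of trace $q/2\pi$. The integrated densities of states of $H'$ and $H'+D_q$ therefore differ by at most $q/2\pi$.

For smooth, compactly supported $g\ge0$ with primitive $h$, it follows that

$$\int_0^1\operatorname{tr}[D_q\,g(H'+sD_q)]\,ds=\operatorname{tr}[h(H'+D_q)-h(H')]\le\frac q{2\pi}\int g .$$

Divide by $q$ and let $q\to0$. For $\Lambda_0\le\Lambda$ we obtain

$$2\pi\operatorname{tr}\big[v\,1_{|\mathcal E|<\Lambda_0}\,g(H')\big]\le\int g .$$

As $\Lambda\to\infty$, $H'\to H$ on the core, and hence in the strong resolvent sense. Letting $\Lambda_0\to\infty$ afterwards proves $\nu\le1$.

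On the critical line, let $\Delta=(-\infty,E_*-1)$. For a state $\psi$,

$$\|1_\Delta(H)\psi\|\le\frac{\|(H-\mathcal E(p))\psi\|}{\mathcal E(p)-E_*+1}.$$

Concentrating $\psi$ at momentum $p$ gives $A_\Delta(p)\le\mathbb E\epsilon_0^2/(\mathcal E(p)-E_*+1)^2$. Integration against $v\,dp=d\mathcal E$ completes the proof of Proposition 1.

## S3. The channel bound

Write the ac part of $\operatorname{Ran}P$ as $\int_I^\oplus\mathcal K_E\,dE$, with $\dim\mathcal K_E=\mathsf n(E)$. A vector $g$ has components $g(E)$. A trace-class $K=\sum|g_j\rangle\langle h_j|$ has components $K(E)=\sum|g_j(E)\rangle\langle h_j(E)|$, and $\int_I\|K(E)\|_1dE\le\|PKP\|_1$.

Call a vector $\phi$ in this subspace *regular* if $\|\phi(E)\|\le1$. For regular $\phi,\phi'$, Plancherel's theorem gives (cf. [17])

$$\int\langle\phi'_t|K|\phi_t\rangle dt=2\pi\int_I\langle\phi'(E)|K(E)|\phi(E)\rangle dE,\qquad\int|\langle\phi_t'|K|\phi_t\rangle|\,dt\le2\pi\|PKP\|_1. \tag{S6}$$

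Suppose that $F$ vanishes at infinity and $P[H,F_L]P$ is trace class. Then $F_L$ is compact, so $\langle\phi'_t|F_L|\phi_t\rangle\to0$ as $t\to\pm\infty$. Consequently

$$[H,F_L](E)=0\ \text{ a.e.},\qquad\int\operatorname{sgn}(t)\,\langle\phi_t'|i[H,F_L]|\phi_t\rangle\,dt=-2\langle\phi'|F_L|\phi\rangle. \tag{S7}$$

**Step 1: spatial averages.** The array $\langle\chi_n(E)|\chi_{n'}(E)\rangle$ is stationary. Put $\nu_{\rm ac}(E)=2\pi\,\mathbb E\|\chi_0(E)\|^2\le\nu(E)$. For continuous $f=O(x^{-2})$, the ergodic theorem gives

$$\mathbb E\int_I\Big|\operatorname{Tr}J_L(f)(E)-\frac{\nu_{\rm ac}(E)}{2\pi}\int f\Big|\,dE\to0. \tag{S8}$$

We also claim that

$$\mathbb E\int_I\|J_L(y_\zeta')(E)\|\,dE\to0. \tag{S9}$$

To see this, replace $\chi_n(E)$ by zero wherever its norm exceeds a large constant. The error is small uniformly in $L$.

For the truncated vectors, $\mathbb E\int_I|\langle\chi_0(E)|\chi_n(E)\rangle|^2dE$ is a positive-definite sequence in $n$. It is therefore the Fourier transform of a finite measure $\mu$. The mean squared Hilbert–Schmidt norm equals

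$$\int\Big|\frac1L\sum_ny_\zeta'(n/L)e^{iqn}\Big|^2d\mu(q).$$

The integrand is bounded and tends to zero for every $q$. This includes $q=0$, because $\int y'_\zeta=0$. This proves (S9).

**Step 2: one of the two amplitudes vanishes.** Equations (S4), (S5), (S7) and (S9) give

$$\mathbb E\int_I\|\alpha_\zeta(E)\|\,\|\beta_\zeta(E)\|\,dE\to0. \tag{S10}$$

Fix an integer $\Lambda>1$. Let $\alpha^*(E)$ and $\beta^*(E)$ be the suprema of these two norms over the segment $\zeta\in[i,i\Lambda]$.

The vectors $\alpha_\zeta(E)$ and $\beta_\zeta(E)$ are respectively analytic and antianalytic in $\zeta$, so their log-norms are subharmonic. Enclose the segment in a circle in the upper half-plane, and let $\oint$ denote the average over it. Poisson's inequality gives constants $c_1,c_2>0$ such that

$$\log(\alpha^*\beta^*)\le c_2\oint\big(\log^+\|\alpha_\zeta\|+\log^+\|\beta_\zeta\|\big)-c_1\oint\log^-\big(\|\alpha_\zeta\|\|\beta_\zeta\|\big).$$

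The first integral is bounded in mean. The second tends to infinity in measure, by (S10) and Jensen's inequality. Hence $\min(\alpha^*,\beta^*)\to0$ in measure, jointly in the disorder and in $E$.

**Step 3: a logarithmic test function.** Take

$$F(x)=\log\frac{x-i\Lambda}{x-i}=-i\int_1^\Lambda y_{is}(x)\,ds .$$

It vanishes at infinity and satisfies

$$F(0)=\log\Lambda,\qquad\int|\operatorname{Re}F'|=2\log\Lambda,\qquad\int|\operatorname{Im}F'|\le2\pi .$$

Choose a sequence $L\to\infty$ and numbers $\delta_L\to0$ such that, almost surely, all of the following tend to zero:

- the error in (S4);
- the errors in (S8) for $f=|\operatorname{Re}F'|$ and $f=|\operatorname{Im}F'|$;
- the measure of $\{E\in I:\min(\alpha^*,\beta^*)>\delta_L\}$;
- the quantity $\delta_L\int_1^\Lambda(\|P\alpha_{is}\|+\|P\beta_{is}\|)\,ds$.

Fix such a realization and a Borel set $\Delta\subset I$ on which $\mathsf n\ge k$. Choose $\phi^1,\dots,\phi^k$ whose components are orthonormal for $E\in\Delta$ and zero elsewhere. For $\phi=\phi^j$, let $\phi_A$ be its restriction to $\{\alpha^*\le\delta_L\}$ and $\phi_B$ its restriction to $\{\beta^*\le\delta_L<\alpha^*\}$.

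Apply (S7) to the pair $(\phi_A,\phi)$ with $F_L$. Apply it also to $(\phi_B,\phi)$ with $\bar F_L$, for which the right side of (S4) is replaced by its adjoint. In each case the rank-one terms meet the small amplitude on the left. By Plancherel, they are bounded by a constant times the last quantity in the list.

Since $\phi_A+\phi_B\to\phi$, and both $F_L\phi$ and $\bar F_L\phi$ tend to $(\log\Lambda)\phi$, adding the two identities gives

$$-2|\Delta|\log\Lambda+o(1)=\int\operatorname{sgn}(t)\Big[\langle(\phi_A+\phi_B)_t|J_L(\operatorname{Re}F')|\phi_t\rangle+i\langle(\phi_A-\phi_B)_t|J_L(\operatorname{Im}F')|\phi_t\rangle\Big]dt .$$

The components of $\phi_A\pm\phi_B$ are $\phi(E)$, $-\phi(E)$ or zero. By Cauchy–Schwarz and Plancherel, the modulus of the right side is at most

$$2\pi\int_\Delta\big\langle\phi(E)\big|J_L\big(|\operatorname{Re}F'|+|\operatorname{Im}F'|\big)(E)\big|\phi(E)\big\rangle\,dE .$$

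Sum over $j$, bound the sum by the trace, and use (S8). This yields

$$2k|\Delta|\log\Lambda\le(2\log\Lambda+2\pi)\int_\Delta\nu_{\rm ac}\,dE .$$

Letting $\Lambda\to\infty$ gives $k|\Delta|\le\int_\Delta\nu$, which proves Proposition 2.

## S4. The delocalized phase

Here $c=0$, so Lemma 1 applies to $F=\frac12+\frac1\pi\arctan$, for which $\int F'=1$.

**No singular spectrum.** Let $P_s$ project onto the singular part of $\operatorname{Ran}P$. A bounded self-adjoint operator with purely singular spectrum is the sum of a diagonalizable self-adjoint operator and a trace-class one [18]. Any trace-class commutator of it with a bounded operator therefore has trace zero.

Applying this to $HP_s$ and $P_sF_LP_s$ gives $\operatorname{Tr}P_s[H,F_L]P_s=0$. Averaging (S4) then yields

$$0=\mathbb E\|P_s\chi_0\|^2\ge v_0\,\mathbb E\langle0|P_s|0\rangle .$$

The inequality holds because $\mathbb EP_s$ is a nonnegative multiplier. By stationarity, $P_s=0$ almost surely.

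**Quantization.** For nonreal $z$ and $G_z=(H-z)^{-1}$, the operator $[F_L,G_z]=G_z[H,F_L]G_z$ is trace class. Its diagonal in the site basis vanishes, so its trace is zero. Averaging (S4) gives

$$\int\frac{\nu(E)}{(E-z)^2}\,dE=0 .$$

Thus the Poisson integral of $\nu$ is constant, and so is $\nu$. The spectrum is ac, so $\mathsf n\ge1$ on a set of positive measure. Propositions 1 and 2 now give $\nu\equiv1$ and $\mathsf n\le1$.

Since $\nu_{\rm ac}=\nu=1$, Eq. (S8) shows that $\mathcal K_E\neq0$ for almost every $E$. This proves part 1.

**Transport.** The fibers are one dimensional, so $J_L(F')(E)$ equals its trace. For regular $\phi$, Eqs. (S4), (S6) and (S8) give

$$\langle\phi_t|F_L|\phi_t\rangle\Big|_{t=-\infty}^{t=+\infty}\longrightarrow\|\phi\|^2$$

along a sequence of $L$. Since $F_L-\Theta_0$ is compact, the left side is unchanged when $F_L$ is replaced by $\Theta_0$. As $0\le\Theta_0\le1$, Eq. (1) follows, and it extends to all states by density.

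Equation (2) follows from (S6) with $K=\sum_{n=1}^L|n\rangle\langle n|$. One applies the ergodic theorem to the local spectral densities, viewed as elements of $L^1(I)$.

## S5. Absence of eigenvalues on the critical line

The idea is that two distant, nearly degenerate bound states would make the local term in (S4) of rank two. The rank-one term could not cancel it.

Suppose that $H$ has an eigenvalue in $I$ with positive probability. Let $P_E$ denote its eigenprojections. For each site $x$, let $E_x\in I$ be the smallest energy that maximizes $\|P_E|x\rangle\|$, and set $\psi_x=P_{E_x}|x\rangle$.

This family is covariant and satisfies $\sum_x|\langle\psi_x|g\rangle|^2\le\|g\|^2$. By tightness there is a compact set $\mathcal C\subset\ell^2$, with norms at least $c_0>0$, such that $\psi_0\in\mathcal C$ with probability $2\varrho>0$.

Call $x$ *good* if $\psi_x$ lies in the translate of $\mathcal C$ by $x$. With probability tending to one, there are at least $\varrho L$ good sites in $[1,L]$.

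Take $F=y_i$ and $w=\min(v,\Lambda)^{1/2}$ with $\Lambda\ge v_0$. By Lemma 1 and (S1),

$$i[H,F_L]=\frac1L\,wF'(X/L)w+|\alpha_i\rangle\langle\beta_i|+\mathcal R,\qquad\lim_{\Lambda\to\infty}\limsup_{L\to\infty}\mathbb E\|P\mathcal RP\|_1=0. \tag{S11}$$

Fix $\Lambda$ and a large integer $D$. Divide $I$ into $\lfloor\varrho L/2D\rfloor$ equal intervals. Among the good sites whose energies lie in the same interval, form disjoint pairs with $|x-x'|\ge D$ for as long as possible. At most $D$ sites are left over per interval. We obtain at least $\varrho L/4$ pairs, each with $|E_x-E_{x'}|\le C_D/L$.

Multiply (S11) by $L$, and consider its $2\times2$ matrix in the vectors $\psi_x,\psi_{x'}$ of one pair.

- **Left side.** By compactness, $F_L\psi_x=F(x/L)\psi_x+o(1)$ uniformly over good sites. Also $(E_x-E_{x'})\langle\psi_x|\psi_{x'}\rangle=0$. Hence this matrix is $o(1)$.
- **Local term.** Its diagonal entries are $F'(x/L)\|w\psi_x\|^2+o(1)$ and likewise for $x'$, with $|F'|\ge\frac12$ on $[0,1]$. Its off-diagonal entries are arbitrarily small for large $D$. So both singular values exceed $v_0c_0^2/4$ for large $D$ and $L$.
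- **Second term.** It has rank one.

The matrix of $L\mathcal R$ therefore has norm at least $v_0c_0^2/5$. Sum over the pairs, using the bound $\sum_x|\langle\psi_x|g\rangle|^2\le\|g\|^2$. This gives

$$\|P\mathcal RP\|_1\ge\varrho v_0c_0^2/20$$

with probability tending to one. The constant does not depend on $\Lambda$, which contradicts (S11).

## S6. Analyticity of the current

For bounded hopping and strong Gaussian disorder, analyticity of the density of states is classical [19]. We need arbitrary $W$ and unbounded hopping. We replace each random energy by a damped auxiliary system, in the spirit of pseudomodes [20], and then apply a complex deformation [21]. The notation of this section is local.

**Step 1: regularization.** Multiply $\mathcal E$ by a smooth cutoff at scale $\varepsilon$ that vanishes near $p=0$ modulo $2\pi$. Put the model on a ring of $N$ sites, and call its hopping $T'$.

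Let $d_k$ be the kernel of $(1-S)(T'-z)$, where $S$ is the shift, $\operatorname{Re}z\in I$ and $|\operatorname{Im}z|\le1$. The derivative of its symbol is at most $C\operatorname{dist}(p,2\pi\mathbb Z)^{a-1}$, uniformly in $\varepsilon$. It is therefore bounded in $L^s$ for some $s\in(1,2]$. The Hausdorff–Young and Hölder inequalities give

$$\sum_k|d_k|\le C,\qquad\sum_{|k|>R}|d_k|\to0\quad(R\to\infty), \tag{S12}$$

uniformly in $\varepsilon$ and $z$. Periodization to the ring preserves both bounds.

**Step 2: one site.** The function $g(z)=\mathbb E(\epsilon_0-z)^{-1}$ continues from the upper half-plane to an entire function. It has $\operatorname{Im}g>0$ for $\operatorname{Im}z\ge0$. Shifting the contour gives $g=-z^{-1}-W^2z^{-3}+O(z^{-5})$ for $\operatorname{Im}z\ge-2$.

Hence $\Sigma(z)=-z-1/g(z)$ is analytic in some half-plane $\operatorname{Im}z\ge-\gamma_0$. There it satisfies

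$$\Sigma=-W^2/z+O(z^{-3}),\qquad|\Sigma'|\le C_0/(1+|z|^2),$$

and $\operatorname{Im}\Sigma>0$ on the real axis.

Given $\Lambda\ge1$ and a small $\gamma>0$, put $\lambda^2=2C_0\gamma/\Lambda$ and

$$\Sigma_1(z)=\Sigma(z-i\gamma)-\frac{\lambda^2}{z+i\Lambda}.$$

For real $|x|\le\Lambda$ and $\gamma$ small enough, $\operatorname{Im}\Sigma_1(x)\ge\frac12\operatorname{Im}\Sigma(x)$. For $|x|\ge\Lambda$,

$$\operatorname{Im}\Sigma_1(x)\ge-\frac{C_0\gamma}{x^2}+\frac{2C_0\gamma}{x^2+\Lambda^2}\ge0 .$$

Thus $\Sigma_1(z)=\int\xi(x)^2dx/(x-z)$ for some $\xi\ge0$ with $\|\xi\|^2=W^2+\lambda^2$. On $\mathfrak h=\mathbb Ce\oplus L^2(\mathbb R)\oplus\mathbb C$, define

$$\mathsf V=\begin{pmatrix}0&\langle\xi|&i\lambda\\|\xi\rangle&x-i\gamma&0\\i\lambda&0&-i(\Lambda+\gamma)\end{pmatrix}.$$

The Schur complement gives $\langle e|(\mathsf V-z)^{-1}|e\rangle=g(z)$. Therefore

$$\langle e|e^{-it\mathsf V}|e\rangle=\mathbb Ee^{-it\epsilon_0}\qquad(t\ge0).$$

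With $\Pi=|e\rangle\langle e|$ and $Q=1-\Pi$, completing a square gives

$$\operatorname{Im}\mathsf V\le-\gamma Q+\frac{2C_0\gamma}{\Lambda^2}\,\Pi. \tag{S13}$$

Let $b$ be the normalized restriction of $\xi$ to $[-1,1]$. Then $w:=\langle b|\mathsf V|e\rangle=\langle e|\mathsf V|b\rangle\ge w_0>0$. Moreover $\mathsf V$ and $\mathsf V^*$ map $e$ and $b$ to vectors of bounded norm. These bounds are uniform in $\Lambda$ and small $\gamma$.

**Step 3: deformation.** On $\ell^2(\mathbb Z_N)\otimes\mathfrak h^{\otimes N}$, put

$$\mathcal L=T'+\sum_n|n\rangle\langle n|\otimes\mathsf V_n,\qquad\iota\psi=\psi\otimes e^{\otimes N}.$$

Expand the evolution in powers of $T'$. Each path is weighted by $\prod_n\langle e|e^{-i\ell_n\mathsf V}|e\rangle$, where $\ell_n$ is the time it spends at site $n$. This is exactly its disorder average. Hence, for $\operatorname{Im}z\ge1$,

$$\mathcal G(z):=\mathbb E(T'+V-z)^{-1}=\iota^*(\mathcal L-z)^{-1}\iota .$$

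Fix $R\ge1$ such that the tail in (S12) is at most $w_0/2$. Define

$$y=i|b\rangle\langle e|-i|e\rangle\langle b|,\qquad\mathcal Y=\sum_{0<|n-n'|\le R}Q_{n'}\,y_n,\qquad\mathcal L_\kappa=e^{\kappa\mathcal Y}\mathcal Le^{-\kappa\mathcal Y}.$$

The operator $\mathcal Y$ is self-adjoint, commutes with $T'$ and annihilates $e^{\otimes N}$. So $\mathcal L$ may be replaced by $\mathcal L_\kappa$ in the formula for $\mathcal G$. Below, constants $C$ do not depend on $N,\varepsilon,\Lambda,\gamma$.

The commutator $B_n=[\mathcal Y,\mathsf V_n]$ is bounded and acts on $2R+1$ sites. In each term, a further commutator with $\mathcal Y$ adds at most one site. Thus $\|\mathrm{ad}_{\mathcal Y}^kB_n\|\le C^{k+1}k!$, as in [22], and

$$\mathcal L_\kappa=\mathcal L+\kappa\sum_n|n\rangle\langle n|\otimes B_n+O(\kappa^2).$$

Since $\langle e|[y,\mathsf V]|e\rangle=-2iw$ and $\langle e|[Q,\mathsf V]|e\rangle=0$,

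$$\Pi_nB_n\Pi_n=-2iw\,\Pi_n\sum_{0<|k|\le R}Q_{n+k}.$$

For a vector $u=(u_n)$, define

$$q^2=\sum_n\|Q_nu_n\|^2,\qquad\mathcal D=\sum_n\sum_{|k|\le R}\|Q_{n+k}u_n\|^2 .$$

For a small $\vartheta>0$, choose $\Lambda$ with $2C_0/\Lambda^2\le\vartheta^2$. Then choose $\gamma$ small, and set $\kappa=\vartheta\gamma$. By (S13),

$$\begin{aligned}-\operatorname{Im}\langle u|\mathcal L_\kappa u\rangle&\ge\gamma q^2+2w\kappa(\mathcal D-q^2)-C\kappa q\|u\|-(\vartheta^2\gamma+C\kappa^2)\|u\|^2\\&\ge\gamma\big(2w_0\vartheta\,\mathcal D-C\vartheta^2\|u\|^2\big).\end{aligned} \tag{S14}$$

The second line uses $C\kappa q\|u\|\le\frac12\gamma q^2+C'\gamma\vartheta^2\|u\|^2$.

**Step 4: $\mathcal D$ controls the norm.** Let $(\mathcal L_\kappa-z)u=f$. Then $(\mathcal L-z)u=f'$, with $\|f'\|\le\|f\|+C\kappa\|u\|$. Subtracting neighboring components gives

$$\mathsf V_nu_n-\mathsf V_{n-1}u_{n-1}+\sum_kd_ku_{n-k}=f'_n-f'_{n-1}.$$

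Take the inner product with $\eta_n=(|b\rangle\langle e|)_n\,\Pi_{n-1}u_n$, which lies in the range of $Q_n$. The three terms on the left obey

$$\langle\eta_n|\mathsf V_nu_n\rangle=w\|\Pi_n\Pi_{n-1}u_n\|^2+O(\|u_n\|\|Q_nu_n\|),$$

$$|\langle\eta_n|\mathsf V_{n-1}u_{n-1}\rangle|\le C\|u_n\|\|Q_nu_{n-1}\|,\qquad|\langle\eta_n|u_{n-k}\rangle|\le\|u_n\|\|Q_nu_{n-k}\| .$$

Summing over $n$ and using (S12), we get

$$w(\|u\|^2-\mathcal D)\le C\|u\|\big(\mathcal D^{1/2}+\|f\|+\kappa\|u\|\big)+\tfrac12w_0\|u\|^2 .$$

For small $\kappa$, this gives $\|u\|^2\le C(\mathcal D+\|f\|^2)$. Insert this in (S14) and fix $\vartheta$ small. We obtain a constant $c_1\in(0,1)$ such that

$$(c_1+\operatorname{Im}z)\|u\|^2\le C\|f\|^2+\|u\|\|f\| .$$

Hence $\|u\|\le C_1\|f\|$ on the rectangle $\operatorname{Re}z\in I$, $-c_1/2\le\operatorname{Im}z\le1$. The constants $c_1,C_1$ are independent of $N$ and $\varepsilon$.

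The top edge of the rectangle lies in the resolvent set, by (S13). By connectedness so does the whole rectangle. Thus $\mathcal G$ continues analytically there, with norm at most $C_1$.

**Step 5: the limit.** The maps $\mathcal B=(\mathcal L_\kappa-T')\iota$ and $\mathcal B'=\iota^*(\mathcal L_\kappa-T')$ are uniformly bounded. So is

$$\mathcal T(z):=(T'-z)\mathcal G(z)(T'-z)-(T'-z)=-\iota^*\mathcal B+\mathcal B'(\mathcal L_\kappa-z)^{-1}\mathcal B .$$

Let $N\to\infty$ and then $\varepsilon\to0$. The regularized Hamiltonians converge on the core, so $\mathcal G(z)$ converges weakly for $\operatorname{Im}z>0$. By Vitali's theorem, the multipliers $\mathcal G(p,z)$ and $\mathcal T=(\mathcal E-z)^2\mathcal G-(\mathcal E-z)$ of the original model are bounded and analytic on the rectangle. It follows that

$$A(p,z)=\frac{\mathcal G(p,z)-\overline{\mathcal G(p,\bar z)}}{2\pi i}$$

is analytic near the interior of $I$ and obeys $|A|\le C/(1+\mathcal E^2)$.

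By Stone's formula, $\nu(E)=\int v(p)A(p,E)\,dp$. Since $v/(1+\mathcal E^2)$ is integrable, $\nu$ is analytic. As $I$ was arbitrary, this proves Proposition 3.

## S7. Below the critical line

For $|\theta|<\pi a/2$ we have $T\ge\mathcal E_{\min}>-\infty$ and $c=0$. By (S3), $[\Theta_0,M]=\sum_j|g_j\rangle\langle h_j|$, with $g_j,h_j\in D(T)$ and $\sum_j\|g_j\|\|h_j\|<\infty$. By (S2),

$$\|P[H,\Theta_0]P\|_1\le\sum_j\|P(T-i)g_j\|\,\|P(T+i)h_j\|. \tag{S15}$$

Put $h=\max I-\mathcal E_{\min}+1$. Condition on the event that $\epsilon_n\in[h,h+1]$ for all $|n|\le\ell$, which has positive probability. The bound (S1) holds under this conditioning, uniformly in $\ell$.

Couple the conditioned potentials so that they agree on their common barrier sites. As $\ell\to\infty$, the Hamiltonians converge on vectors whose Fourier transforms lie in $C_c^\infty(0,2\pi)$. These vectors form a core for the limit operator, whose spectrum lies above $\max I+1$. Hence $P\to0$ strongly.

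By dominated convergence, the conditional mean of (S15) tends to zero. So for every $\delta>0$, the event $\|P[H,\Theta_0]P\|_1<\delta$ has positive probability. By ergodicity, the same bound holds almost surely for $\Theta_x$ at arbitrarily distant sites on both sides.

Apply (S6) and (S7) to the finite-rank projection $\Theta_x-\Theta_{x'}$ between two such sites. Every regular $\phi$ satisfies

$$\langle\phi|\Theta_x-\Theta_{x'}|\phi\rangle\le2\pi\delta .$$

Letting $x\to-\infty$, $x'\to+\infty$ and then $\delta\to0$ gives $\phi=0$. This proves part 3. ∎
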